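\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\SL}{\mathrm{SL}_2}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[The pointwise fourth moment of Hecke--Maass forms]{The pointwise fourth moment of Hecke--Maass forms and sup-norms in half-integral weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the essentially optimal bound $\sum_{t_j\le T}|\phi_j(z)|^4\ll_\epsilon T^{2+\epsilon}$ for the Hecke--Maass cusp forms on $\SL(\BZ)$, uniformly for all points $z$ of the upper half-plane. Such a bound was previously known at Heegner points. The proof uses a theta kernel in two variables, which are kept at hyperbolic distance $2\log T$ from each other. As an application we lower the exponent in the sup-norm problem for half-integral weight Hecke eigenforms from $\frac37$ to $\frac5{12}$, the value that corresponds to the Weyl bound. We also show, without the Ramanujan conjecture, that the Hecke orbits of every point approximate most points at the optimal rate.
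\end{abstract}
\maketitle

\section{Introduction}

Let $\{\phi_j\}$ be an orthonormal basis of Hecke--Maass cusp forms for $\Gamma=\SL(\BZ)$, with Laplace eigenvalues $\frac14+t_j^2$. Iwaniec and Sarnak \cite{IS95} conjectured that $\phi_j(z)\ll t_j^\epsilon$ on compact sets, and they obtained the exponent $\frac5{12}$ from an amplified second moment. A more recent approach realises the fourth moment at a point as the $L^2$-norm of a theta function. It was introduced by Steiner \cite{Ste20} for the three-sphere. It has led to sharp fourth moment bounds for holomorphic forms in the weight aspect, by Khayutin--Steiner \cite{KS20}, and for both holomorphic and Maass forms in the level aspect, by Khayutin--Nelson--Steiner \cite{KNS22}.

For Maass forms in the eigenvalue aspect the expected bound is $\sum_{t_j\le T}|\phi_j(z)|^4\ll T^{2+\epsilon}$. The estimate of \cite{KNS22} is exponential in this aspect. Steiner \cite{Ste23} reduced a sharp bound, jointly in the level and the eigenvalue, to a counting problem that was left open. Assing--Humphries \cite{AH26} proved the expected bound when $z$ is a Heegner point, where the values $\phi_j(z)$ are related to central $L$-values. For an arbitrary point we know of nothing in the literature better than $T^{\frac{17}6+\epsilon}$, which follows from \cite{IS95} and the local Weyl law.

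In this paper we prove the expected bound for the modular group at every point.

\begin{thm}\label{thm:1}
For $T\ge1$ we have
$$
\sup_{z\in\BH}\ \sum_{t_j\le T}|\phi_j(z)|^4\ll_\epsilon T^{2+\epsilon}.
$$
\end{thm}

The exponent $2$ is best possible, since $\|\phi_j\|_4\gg1$ and the sum has $\sim T^2/12$ terms. We do not treat the dependence on the level.

As in \cite{KS20}, we apply Bessel's inequality to a theta function and bound its norm on a Siegel domain by counting pairs of matrices. The new ingredient is the choice of theta function. We give separate variables $\tau_1,\tau_2$ to the positive and the negative part of the determinant form and restrict to pairs at distance $2\log T$. The result is a function on $\Gamma\backslash\SL(\BR)$ that has no definite weight. It detects all $\phi_j$ with $t_j\le T$, and yet it is built from a Gaussian, so no oscillation has to be exploited in the count. Its properties are collected in Theorem \ref{thm:theta}. High in the cusp we use the Fourier expansion instead.

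Our first application concerns holomorphic forms of half-integral weight $k$. For an $L^2$-normalised Hecke eigenform in the Kohnen plus space, Steiner \cite{Ste17} bounded the sup-norm by $k^{\frac37+\epsilon}$, and by $k^{\frac14+\epsilon}$ under the Lindel\"of hypothesis. We improve the unconditional exponent.

\begin{thm}\label{thm:2}
Let $k\in\frac12+\BZ$ with $k\ge\frac52$, and let $f$ be an $L^2$-normalised Hecke eigenform in the Kohnen plus space $S_k^+(\Gamma_0(4))$. Then
$$
\sup_{z\in\BH}y^{\frac k2}|f(z)|\ll_\epsilon k^{\frac5{12}+\epsilon}.
$$
\end{thm}

This falls short of the conjectured exponent $\frac14$, but it is as far as one can go without breaking the Weyl bound. Indeed, let $F$ be the Shimura lift of $f$ and $D$ a fixed fundamental discriminant with $(-1)^{k-\frac12}D>0$. By \cite[Theorem 3]{Ste17} the supremum is $\gg k^{\frac14-\epsilon}L(\frac12,F\times\chi_D)^{\frac12}$. Any exponent below $\frac5{12}$ would therefore give $L(\frac12,F\times\chi_D)\ll k^{\frac13-\delta}$.

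The second application is to the Hecke orbit $\{\gamma z:\gamma\in M_2(\BZ),\ \det\gamma=n\}$, which has at most $n^{1+o(1)}$ points in $\Gamma\backslash\BH$. Discs around these points cannot cover most of the surface unless their radius is at least $n^{-\frac12+o(1)}$, and the Ramanujan conjecture implies that this radius suffices. Unconditional results of this kind are due to Jana--Kamber \cite{JK24} for almost all $z$; see \cite{AH26} for Heegner points. We obtain the statement for every $z$.

\begin{thm}\label{thm:3}
Let $\Omega\subset\BH$ be compact, $z\in\Omega$, $n\ge1$ and $0<\rho\le1$. The set of points of $\Gamma\backslash\BH$ at distance more than $\rho$ from all $\gamma z$, where $\gamma\in M_2(\BZ)$ and $\det\gamma=n$, has measure $\ll_{\Omega,\epsilon}\rho^{-1}n^{-\frac12+\epsilon}$.
\end{thm}

In both applications Theorem \ref{thm:1} serves to separate the weights $|\phi_j(z)|^2$ from the Hecke eigenvalues by Cauchy--Schwarz. Fourth moments are used in a similar way in \cite{KNS22} and \cite{AH26}.

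\section{Notation and Preliminaries}

We write $z=x+iy$, $e(x)=e^{2\pi ix}$ and $G=\SL(\BR)$, and $\CF$ is the standard fundamental domain of $\Gamma$. For $g=\sm abcd$ we put $j(g,z)=cz+d$. The letter $\epsilon$ denotes an arbitrarily small positive number, which may change from line to line, and all implied constants may depend on it. We set
$$
\mathbf n(\xi)=\begin{pmatrix}1&\xi\\0&1\end{pmatrix},\quad
\mathbf a(v)=\begin{pmatrix}v^{\frac12}&0\\0&v^{-\frac12}\end{pmatrix},\quad
\mathbf k(\theta)=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.
$$
On $\Gamma\backslash\BH$ we use the measure $y^{-2}dxdy$. On $\Gamma\backslash G$ we use the invariant probability measure. In the coordinates $\mathbf n(\xi)\mathbf a(v)\mathbf k(\theta)$, with $\xi+iv\in\CF$ and $0\le\theta<\pi$, it is a constant multiple of $v^{-2}d\xi\,dv\,d\theta$.

We take the $\phi_j$ to be real-valued, with $t_j>0$. Their Fourier expansions are
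\begin{equation}\label{eq:fourier}
\phi_j(z)=\rho_j\,y^{\frac12}\sum_{n\ne0}\lambda_j(n)K_{it_j}(2\pi|n|y)e(nx),
\end{equation}
where $\lambda_j(n)$ is the $n$-th Hecke eigenvalue for $n\ge1$, and $\lambda_j(-n)=\pm\lambda_j(n)$. Put
$$
\alpha_j=\frac{|\rho_j|^2}{\cosh\pi t_j},\qquad R_j=\operatorname*{Res}_{s=1}\sum_{n\ge1}\frac{\lambda_j(n)^2}{n^s}.
$$
The product $\alpha_jR_j$ is an absolute constant, and by \cite{Iwa90} and \cite{HL94} we have
\begin{equation}\label{eq:HL}
t_j^{-\epsilon}\ll\alpha_j,R_j\ll t_j^\epsilon.
\end{equation}
The Eisenstein series $E_t(z)=E(z,\frac12+it)$ has the Hecke eigenvalues $\eta_t(n)=\sum_{ad=n}(a/d)^{it}$. The constant function has the eigenvalues $\eta_{i/2}(n)$, and $n^{\frac12}\le\eta_{i/2}(n)\ll n^{\frac12+\epsilon}$.

\begin{defn}
Let $u(z,w)=|z-w|^2/(4\Im z\Im w)$. The Selberg transform of a function $F$ on $[0,\infty)$ is
$$
h(t)=2\int_\BR\int_\BR F\big(\sinh^2\tfrac r2+\xi^2\big)e^{irt}\,d\xi\,dr.
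$$
\end{defn}

Evaluating the integrals gives the two pairs
\begin{align}
F(u)&=e^{-2au},& h(t)&=\Big(\frac{2\pi}a\Big)^{\frac12}\int_\BR e^{-a(\cosh r-1)+irt}dr=:h_a(t),\label{eq:pair1}\\
F(u)&=(1+u)^{-\frac k2},& h(t)&=4\pi\,\frac{\Gamma(\frac{k-1}2+it)\Gamma(\frac{k-1}2-it)}{\Gamma(\frac k2)^2}.\label{eq:pair2}
\end{align}

\begin{prop}\label{prop:pretrace}
Suppose that $h$ is holomorphic and of rapid decay in a strip $|\Im t|\le\frac12+\delta$. Then for $n\ge1$ we have
\begin{multline*}
\frac1{2\sqrt n}\sum_{\substack{\gamma\in M_2(\BZ)\\ \det\gamma=n}}F(u(\gamma z,w))=\frac3\pi h(\tfrac i2)\eta_{i/2}(n)+\sum_jh(t_j)\lambda_j(n)\phi_j(z)\phi_j(w)\\
+\frac1{4\pi}\int_\BR h(t)\eta_t(n)E_t(z)\overline{E_t(w)}\,dt.
\end{multline*}
\end{prop}

\begin{proof}
Apply the $n$-th Hecke operator to \cite[Theorem 7.4]{Iwa02}.
\end{proof}

\begin{prop}\label{prop:kirillov}
For every $j$ and every $\omega\in C_c^\infty(0,\infty)$ there is a smooth function $\Phi$ on $\Gamma\backslash G$, of rapid decay in the cusp, such that $\int_0^1\Phi(\mathbf n(\xi)g)d\xi=0$ for all $g\in G$ and
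$$
\Phi(\mathbf n(\xi)\mathbf a(v))=\sum_{n\ge1}\frac{\lambda_j(n)}{\sqrt n}\,\omega(nv)e(n\xi).
$$
\end{prop}

\begin{proof}
The Kirillov model of the cuspidal representation of $\mathrm{PGL}_2(\BR)$ generated by $\phi_j$ contains $C_c^\infty(\BR^\times)$ among its smooth vectors. See \cite[\S2]{BH08}, where such vectors are used as test functions.
\end{proof}

\begin{prop}\label{prop:horo}
If $\Psi$ is continuous on $\Gamma\backslash G$ and tends to $0$ in the cusp, then
$$
\int_{\Gamma\backslash G}\Psi(g)\,dg=\lim_{v\to0}\int_0^1\Psi(\mathbf n(\xi)\mathbf a(v))\,d\xi.
$$
\end{prop}

\begin{proof}
This is the equidistribution of long closed horocycles \cite{Sar81}.
\end{proof}

We now construct the theta kernel. Fix $z\in\CF$ and put $g_z=\mathbf n(x)\mathbf a(y)$. For $\gamma=\sm abcd\in M_2(\BR)$ write
\begin{equation}\label{eq:conj}
g_z^{-1}\gamma g_z=\begin{pmatrix}a'&b'\\c'&d'\end{pmatrix}=\begin{pmatrix}a-cx&\big(b+(a-d)x-cx^2\big)/y\\cy&d+cx\end{pmatrix}
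\end{equation}
and
$$
P(\gamma)=\frac{(a'+d')^2+(b'-c')^2}4,\qquad Q(\gamma)=\frac{(a'-d')^2+(b'+c')^2}4.
$$
Then $P(\gamma)-Q(\gamma)=\det\gamma$. If $\det\gamma=n>0$, then $Q(\gamma)=n\,u(\gamma z,z)$.

\begin{defn}
For $\tau_1,\tau_2\in\BH$, $g\in G$ and $T\ge2$ we define
$$
\vartheta(\tau_1,\tau_2)=\sum_{\gamma\in M_2(\BZ)}e\big(\tau_1P(\gamma)-\overline{\tau_2}\,Q(\gamma)\big),\qquad
\Theta(g)=\frac{\vartheta\big(g\cdot iT^{-2},\,g\cdot i\big)}{j(g,iT^{-2})\,\overline{j(g,i)}}.
$$
\end{defn}

Fix a smooth function $\omega\ge0$ that is supported in $[1,2]$ and not identically zero. Let $\Phi_j$ be the function that Proposition \ref{prop:kirillov} attaches to $\phi_j$ and $v\mapsto\omega(v/T^2)$.

\begin{thm}\label{thm:theta}
The kernel $\Theta$ has the following properties.
\begin{enumerate}
\item It is left $\Gamma$-invariant.
\item Put $X=X(\theta)=(T^2\cos^2\theta+T^{-2}\sin^2\theta)^{\frac12}$. Then $\Theta(\mathbf n(\xi)\mathbf a(v)\mathbf k(\theta))=\sum_{n\in\BZ}c_n(v,\theta)e(n\xi)$, where
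$$
|c_n(v,\theta)|\le\frac{vT}X\sum_{\det\gamma=n}\exp\Big(-2\pi v\big(X^{-2}P(\gamma)+Q(\gamma)\big)\Big).
$$
\item The $\Phi_j$ are pairwise orthogonal and $\|\Phi_j\|^2\asymp R_j$. If $T$ exceeds an absolute constant and $t_j\le T$, then
$$
\langle\Theta,\Phi_j\rangle\gg R_j\,\phi_j(z)^2.
$$
The implied constants depend only on $\omega$.
\end{enumerate}
\end{thm}

\begin{proof}
Since $P-Q$ is integral on $M_2(\BZ)$, we have $\vartheta(\tau_1+1,\tau_2+1)=\vartheta(\tau_1,\tau_2)$. The lattice $M_2(\BZ)$ is self-dual for the bilinear form $\det(\gamma_1+\gamma_2)-\det\gamma_1-\det\gamma_2$. For this form $M_2(\BR)$ is the orthogonal sum of two planes, on which the determinant equals $P$ and $-Q$ respectively. Hence the Fourier transform of $e(\tau_1P-\overline{\tau_2}Q)$ is
$$
(-i\tau_1)^{-1}(i\overline{\tau_2})^{-1}e\big(-P/\tau_1+Q/\overline{\tau_2}\big),
$$
and Poisson summation gives $\vartheta(-1/\tau_1,-1/\tau_2)=\tau_1\overline{\tau_2}\,\vartheta(\tau_1,\tau_2)$. It follows that
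$$
\vartheta(\delta\tau_1,\delta\tau_2)=j(\delta,\tau_1)\overline{j(\delta,\tau_2)}\,\vartheta(\tau_1,\tau_2)\qquad(\delta\in\Gamma),
$$
which proves (1).

For (2), note that $|j(\mathbf k(\theta),iT^{-2})|=X/T$, so $\mathbf k(\theta)\cdot iT^{-2}=\beta+iX^{-2}$ for some real $\beta=\beta(\theta)$. For $g=\mathbf n(\xi)\mathbf a(v)\mathbf k(\theta)$ the term of $\gamma$ in the numerator of $\Theta(g)$ is therefore
$$
e(\xi\det\gamma)\,e(v\beta P(\gamma))\exp\big(-2\pi v(X^{-2}P(\gamma)+Q(\gamma))\big).
$$
The denominator does not depend on $\xi$ and has modulus $X/(vT)$.

We turn to (3). For $\theta=0$ and $n\ge1$ the same computation gives
$$
c_n(v,0)=v\,e^{-2\pi nv/T^2}\sum_{\det\gamma=n}\exp\big(-2\pi nv(1+T^{-2})u(\gamma z,z)\big).
$$
By Proposition \ref{prop:pretrace} and \eqref{eq:pair1},
\begin{multline}\label{eq:cn}
\sqrt n\,c_n(v,0)=\frac3\pi\eta_{i/2}(n)W_{i/2}(nv)+\sum_l\lambda_l(n)\phi_l(z)^2W_{t_l}(nv)\\
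+\frac1{4\pi}\int_\BR\eta_t(n)|E_t(z)|^2W_t(nv)\,dt,
\end{multline}
where
$$
W_t(v)=2v\,e^{-2\pi v/T^2}h_a(t),\qquad a=\pi v(1+T^{-2}).
$$
By (2) we have $\Theta\ll_{z,T}v$ for $v\ge\frac12$. So Proposition \ref{prop:horo} applies to $\Theta\overline{\Phi_j}$ and gives
$$
\langle\Theta,\Phi_j\rangle=\lim_{v\to0}\sum_{n\ge1}\frac{\lambda_j(n)}{\sqrt n}\,\omega\Big(\frac{nv}{T^2}\Big)c_n(v,0).
$$
In this limit $z$, $T$ and $j$ are fixed. We insert \eqref{eq:cn}. A spectral component with parameter $t$ and Hecke eigenvalues $\lambda(n)$ gives rise to the sum
\begin{equation}\label{eq:mellin}
\sum_{n\ge1}\frac{\lambda_j(n)\lambda(n)}n\,\omega\Big(\frac{nv}{T^2}\Big)W_t(nv)=\frac1{2\pi i}\int_{(2)}\mathcal D(1+s)M_t(s)v^{-s}ds,
\end{equation}
where
$$
\mathcal D(s)=\sum_{n\ge1}\frac{\lambda_j(n)\lambda(n)}{n^s},\qquad M_t(s)=\int_0^\infty\omega(v/T^2)W_t(v)v^{s-1}dv.
$$
Moving the contour in \eqref{eq:pair1} to $\Im r=\pm1$ shows that $W_t$ and each of its derivatives is $O_T(e^{-|t|})$ on $[T^2,2T^2]$. Hence $M_t(s)\ll_{T,A}e^{-|t|}(1+|s|)^{-A}$ in vertical strips.

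The function $\zeta(2s)\mathcal D(s)$ equals $L(s,\phi_j\times\phi_l)$ if $\lambda=\lambda_l$. It equals $L(s+it,\phi_j)L(s-it,\phi_j)$ if $\lambda=\eta_t$, where $t$ is real or $t=\frac i2$. So $\mathcal D$ is holomorphic in $\Re s\ge\frac34$, except for a simple pole at $s=1$ with residue $R_j$ when $\lambda=\lambda_j$. Away from this pole it is polynomially bounded in $s$ and $t$, by convexity. We move the contour in \eqref{eq:mellin} to $\Re s=-\frac14$. By the local Weyl law \cite[Proposition 7.2]{Iwa02}, the new integrals contribute $O_{z,T,j}(v^{\frac14})$ when summed over the whole spectrum. We conclude that
\begin{equation}\label{eq:inner}
\langle\Theta,\Phi_j\rangle=R_j\,\phi_j(z)^2\int_0^\infty\omega(v/T^2)W_{t_j}(v)\frac{dv}v.
\end{equation}
The same argument gives $\langle\Phi_l,\Phi_j\rangle=\delta_{lj}R_j\int_0^\infty\omega(v)^2\frac{dv}v$.

Finally, we substitute $r\mapsto r/\sqrt a$ in \eqref{eq:pair1}. Dominated convergence gives
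$$
h_a(t)=\frac{2\pi}a\Big(e^{-t^2/(2a)}+o(1)\Big)\qquad(a\to\infty),
$$
uniformly for real $t$. Hence $W_t(v)\gg1$ for $T^2\le v\le2T^2$ and $|t|\le T$, once $T$ is large. Now (3) follows from \eqref{eq:inner}.
\end{proof}

\begin{cor}\label{cor:bessel}
For large $T$ we have
$$
\sum_{t_j\le T}|\phi_j(z)|^4\ll T^\epsilon\int_0^\pi\Bigg(\int_{\frac12}^1|c_0(v,\theta)|^2\frac{dv}{v^2}+\int_{\frac12}^\infty\sum_{n\ne0}|c_n(v,\theta)|^2\frac{dv}{v^2}\Bigg)d\theta.
$$
\end{cor}

\begin{proof}
On the fundamental domain $\xi+iv\in\CF$, define $\Theta^*=\Theta-c_0(v,\theta)$ for $v>1$ and $\Theta^*=\Theta$ for $v\le1$. As $\Phi_j$ has no constant term, $\langle\Theta^*,\Phi_j\rangle=\langle\Theta,\Phi_j\rangle$. Bessel's inequality and Theorem \ref{thm:theta}(3) give $\sum_{t_j\le T}R_j\phi_j(z)^4\ll\|\Theta^*\|^2$. Now use \eqref{eq:HL}, enlarge $\CF$ to $|\xi|\le\frac12$, $v\ge\frac12$, and apply Parseval's identity in $\xi$.
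\end{proof}

We also need some standard estimates. For $t\in\BR$ and $X>0$ put
\begin{equation}\label{eq:V}
V_t(X)=e^{\frac{\pi t}2}K_{it}(X)=\frac12\int_\BR e^{i(tr-X\sinh r)}dr,
\end{equation}
where the integral is improper.

\begin{prop}\label{prop:K}
For $t\in\BR$ and $X\ge1$ we have $V_t(X)^2\ll X^{-\frac12}\big(1+|X-|t||\big)^{-\frac12}$.
\end{prop}

\begin{proof}
This is a weak form of the classical bound $V_t(X)\ll\min(X^{-\frac13},|X^2-t^2|^{-\frac14})$; see \cite{BST13}.
\end{proof}

For a finite sequence $a=(a_n)$ we write $\|a\|_1$ and $\|a\|_2$ for its $\ell^1$ and $\ell^2$ norms.

\begin{prop}\label{prop:jutila}
For $K,N\ge1$ we have
$$
\sum_{K\le t_j\le K+1}\Big|\sum_{n\le N}a_n\lambda_j(n)\Big|^2\ll(KN)^\epsilon(K+N)\|a\|_2^2.
$$
\end{prop}

\begin{proof}
See \cite{Jut00}; the weights $\alpha_j$ are removed by \eqref{eq:HL}.
\end{proof}

For sparse sequences the following well-known consequence of Weil's bound is more efficient.

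\begin{prop}\label{prop:weil}
For $T,N\ge1$ we have
$$
\sum_{t_j\le T}\Big|\sum_{n\le N}a_n\lambda_j(n)\Big|^2\ll(TN)^\epsilon\big(T^2\|a\|_2^2+N^{\frac12}\|a\|_1^2\big).
$$
\end{prop}

\begin{proof}
By \eqref{eq:HL} and positivity we may insert the weights $\alpha_jH(t_j)$, where $H(t)=e^{-t^2/T^2}$, and add the continuous spectrum. We open the square and apply the Kuznetsov formula \cite[Theorem 2.2]{Mot97}. The diagonal contributes $O(T^2\|a\|_2^2)$. The remaining terms are
$$
\sum_{m,n}a_m\overline{a_n}\sum_{c\ge1}\frac{S(m,n;c)}cH^+\Big(\frac{4\pi\sqrt{mn}}c\Big),
$$
where, by the Mehler--Sonine formula,
$$
H^+(X)=\frac2{\pi^2}\int_\BR\cos(X\cosh r)J(r)\,dr,\qquad J(r)=\int_\BR t\tanh(\pi t)H(t)e^{2itr}dt.
$$
Integrating by parts twice and moving the contour to $\Im t=\pm\frac38$ gives $J(r)\ll r^{-2}e^{-\frac34|r|}$, uniformly in $T$. Also $\int_\BR J(r)dr=0$ by Fourier inversion. So we may replace $\cos(X\cosh r)$ by
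$$
\cos(X\cosh r)-\cos X\ll\big(X(\cosh r-1)\big)^{\frac12+\epsilon},
$$
and we obtain $H^+(X)\ll X^{\frac12+\epsilon}$. By Weil's bound the sum over $c$ is then $\ll(mn)^{\frac14+\epsilon}$.
\end{proof}

A crude mean value estimate for the Eisenstein series will be enough.

\begin{prop}\label{prop:eis}
For $z\in\CF$ and $T\ge\max(2,y)$ we have
$$
\int_{-T}^T|E_t(z)|^2dt\ll T^{1+\epsilon}\big(y+T^{\frac12}\big).
$$
\end{prop}

\begin{proof}
For $\nu=(c,d)\in\BZ^2\setminus\{0\}$ put $q(\nu)=(cx+d)^2/y+c^2y$. Then $q(\nu)\ge1/y$, and the number of $\nu$ with $q(\nu)\le2N$ is $\ll N+\sqrt{Ny}$. The function $Z(s)=\sum_\nu q(\nu)^{-s}$ equals $2\zeta(2s)E(z,s)$. Its completion $\pi^{-s}\Gamma(s)Z(s)$ is invariant under $s\mapsto1-s$, and its only poles are at $0$ and $1$, with residues $\mp1$.

We use the approximate functional equation with the weight $e^{w^2}$, as in the proof of \cite[Theorem 5.3]{IK04}. For $|t|\le T$ the polar terms and the terms with $q(\nu)>T^{1+\epsilon}$ contribute $O(1)$. In the remaining terms we move the contour to $\Re w=\epsilon$. Since $\zeta(1+2it)^{-1}\ll\log T$, this gives
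$$
E_t(z)\ll T^\epsilon+T^\epsilon\int_\BR\Big|\sum_{q(\nu)\le T^{1+\epsilon}}q(\nu)^{-\frac12-\epsilon-it-i\xi}\Big|e^{-\xi^2/2}d\xi.
$$
Split the sum into $O(\log T)$ ranges $N\le q(\nu)<2N$, with $1/y\le N\le T^{1+\epsilon}$. By majorising the interval $[-T,T]$ with a Fej\'er kernel, we see that the integral over $t$ of the square of one such piece is
$$
\ll T^{1+\epsilon}N^{-1}\#\big\{(\nu_1,\nu_2):q(\nu_1),q(\nu_2)<2N,\ q(\nu_1)-q(\nu_2)\ll N/T\big\},
$$
uniformly in $\xi$. Given $\nu_1$, there are $\ll1+\sqrt{N/y}$ choices for $c_2$ and then $\ll1+\sqrt{Ny/T}$ choices for $d_2$. The last display is therefore
$$
\ll T^{1+\epsilon}\Big(\sqrt{y/N}+\sqrt{N/y}\Big)\Big(1+\sqrt{Ny/T}\Big)\ll T^{1+\epsilon}\big(y+T^{\frac12}\big).
$$
\end{proof}

\section{Proofs of Theorems}

For Theorem \ref{thm:1} we may assume that $z\in\CF$ and that $T$ is large. Corollary \ref{cor:bessel} and Theorem \ref{thm:theta}(2) lead us to the quantity
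$$
\CN(A,B)=\#\big\{(\gamma_1,\gamma_2)\in M_2(\BZ)^2:\det\gamma_1=\det\gamma_2,\ P(\gamma_i)\le A^2,\ Q(\gamma_i)\le B^2\big\}.
$$
The case $A=T$, $B=1$ is essentially the count that appears in \cite{KS20} for holomorphic forms of weight $T^2$. As there, we split off the trace and use the divisor bound.

\begin{lem}\label{lem:count}
Let $A,B>0$ and $m=\min(A,B)$. Then
$$
\CN(A,B)\ll(1+B)^6(1+A)^{1+\epsilon}\big(1+A+m^2y^2\big).
$$
\end{lem}

\begin{proof}
A matrix $\gamma$ is determined by its trace $s=a+d$ and the vector $w=(a-d,b,c)\in\BZ^3$. We have $4\det\gamma=s^2-D(w)$, where $D(w)=(a-d)^2+4bc$. By \eqref{eq:conj}, the conditions $P\le A^2$ and $Q\le B^2$ imply $|s|\le2A$ and
\begin{equation}\label{eq:box}
|b'-c'|\le2A,\qquad|b'+c'|\le2B,\qquad|a-d-2cx|\le2B.
\end{equation}
These three inequalities involve only $w$. Let $\mathcal W$ be the set of their solutions in $\BZ^3$. As $|c|y=|c'|\le A+B$, there are $\ll1+(A+B)/y$ choices for $c$. Then there are $\ll1+B$ choices for $a-d$, and then $\ll1+my$ choices for $b$. Since $y\gg1$, we get
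\begin{equation}\label{eq:W}
|\mathcal W|\ll(1+B)^3(1+A+my).
\end{equation}

We have to count the solutions of $s_1^2-s_2^2=D(w_1)-D(w_2)$. By the divisor bound, those with $D(w_1)\ne D(w_2)$ number $\ll(1+A)^\epsilon|\mathcal W|^2$, which is acceptable.

If $D(w_1)=D(w_2)$, there are $\ll1+A$ choices for $(s_1,s_2)$. Let $r_0(D)$ and $r_1(D)$ count the $w\in\mathcal W$ with $D(w)=D$ and with $c=0$ and $c\ne0$ respectively. Since $D(w)$ is invariant under conjugation,
$$
D(w)=(a'-d')^2+(b'+c')^2-(b'-c')^2.
$$
So by \eqref{eq:box}, the value $D$ determines $|b'-c'|$ up to $O(B)$, and hence also $|c|y$ up to $O(B)$. This leaves $\ll(1+B)^2$ choices for $(c,a-d)$. If $c\ne0$, these numbers and $D$ determine $b$. Thus $r_1(D)\ll(1+B)^2$. We also have $\sum_Dr_0(D)\ll(1+B)(1+my)$. With \eqref{eq:W} we obtain
\begin{align*}
\sum_D\big(r_0(D)+r_1(D)\big)^2&\ll(1+B)^2\big((1+my)^2+|\mathcal W|\big)\\
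&\ll(1+B)^5(1+A+m^2y^2),
\end{align*}
and the lemma follows.
\end{proof}

We pass to Gaussian weights by bounding them from above with $\CN(lA,lB)$, $l=1,2,\dots$. For $A\le2T$ and $B\le2$ this gives
\begin{equation}\label{eq:gauss}
\begin{aligned}
\sum_{n\in\BZ}\Big(\sum_{\det\gamma=n}e^{-\pi(P(\gamma)/A^2+Q(\gamma)/B^2)}\Big)^2&\le\sum_{l\ge1}e^{-\pi(l-1)^2}\CN(lA,lB)\\
&\ll T^\epsilon(1+A)(1+A+m^2y^2).
\end{aligned}
\end{equation}
We use this with $A=Xv^{-\frac12}$ and $B=v^{-\frac12}$, where $T^{-1}\le X\le T$ and $v\ge\frac12$. Put $Y=\max(X,1)$. If $\det\gamma\ne0$, then $\max(P,Q)\ge1$, and so
$$
\exp\big(-2\pi v(X^{-2}P+Q)\big)\ll e^{-v/Y^2}\exp\big(-\pi v(X^{-2}P+Q)\big).
$$
For $v\le1$ this holds trivially for all $\gamma$. By Theorem \ref{thm:theta}(2) and \eqref{eq:gauss}, the expression in brackets in Corollary \ref{cor:bessel} is therefore
\begin{align*}
&\ll\frac{T^{2+\epsilon}}{X^2}\int_{\frac12}^\infty e^{-v/Y^2}\Big(1+\frac X{\sqrt v}\Big)\Big(1+\frac X{\sqrt v}+\frac{\min(X,1)^2y^2}v\Big)dv\\
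&\ll\frac{T^{2+\epsilon}}{X^2}\big(Y^2+Y\min(X,1)^2y^2\big)\ll T^{2+\epsilon}\Big(1+\frac1{X^2}+\frac{y^2}X\Big).
\end{align*}
From the definition of $X(\theta)$ we find
$$
\int_0^\pi\frac{d\theta}{X^2}=\pi,\qquad\int_0^\pi\frac{d\theta}X\ll\frac{\log T}T.
$$
We have proved the following.

\begin{prop}\label{prop:low}
For $z\in\CF$ and $T\ge1$ we have
$$
\sum_{t_j\le T}|\phi_j(z)|^4\ll T^\epsilon\big(T^2+Ty^2\big).
$$
\end{prop}

This is Theorem \ref{thm:1} for $y\le T^{\frac12}$. For larger $y$ the Fourier expansion of $\phi_j$ is so short that its square can be handled by the large sieve on intervals of length one.

\begin{prop}\label{prop:high}
For $T\ge1$ and $y\ge T^{\frac12}$ we have $\sum_{t_j\le T}|\phi_j(z)|^4\ll T^{2+\epsilon}$.
\end{prop}

\begin{proof}
We may assume that $T$ is large. For $0\le t\le T$ and $X\ge2\pi T$ we have $|V_t(X)|\le e^{\pi T/2}K_0(X)\ll e^{-X/2}$. So the terms of \eqref{eq:fourier} with $|n|>N:=T/y$ are negligible, and we may assume $1\le N\le T^{\frac12}$.

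We first remove the dependence of the Bessel functions on $t_j$. Let $\chi$ be a smooth function that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$, and put $R=2\log T$. Define $\widetilde V_t(X)$ by inserting $\chi(r/R)$ in the integral \eqref{eq:V}. Then $\widetilde V_t(X)\ll R$ for all real $t$. If $|t|\le2T$, $X\ge1$ and $|r|\ge R$, the derivative of the phase in \eqref{eq:V} has size $\asymp X\cosh r\gg T^2$, and the higher derivatives are $\ll X\cosh r$. Repeated integration by parts gives $V_t(X)=\widetilde V_t(X)+O(T^{-100})$ for such $t$ and $X$.

Choose a Schwartz function $\psi$ with $\int_\BR\psi(s)e^{-isr}ds=1$ for $|r|\le2$. Then $\widetilde V_t(X)=\int_\BR R\psi(R(t-s))\widetilde V_s(X)ds$. Consequently, for $0\le t\le T$ and $X\ge1$,
$$
V_t(X)=\int_{|s-t|\le T^\epsilon}R\psi(R(t-s))V_s(X)\,ds+O(T^{-100}).
$$
We insert this in \eqref{eq:fourier}. By \eqref{eq:HL} and H\"older's inequality,
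\begin{equation}\label{eq:holder}
|\phi_j(z)|^4\ll T^\epsilon\sum_\pm\int_{|s-t_j|\le T^\epsilon}\Big|\sum_{n\le N}a_n^\pm(s)\lambda_j(n)\Big|^4ds+T^{-10},
\end{equation}
where $a_n^\pm(s)=y^{\frac12}V_s(2\pi ny)e(\pm nx)$.

For any sequence $(a_n)_{n\le N}$ the Hecke relations give
$$
\Big(\sum_{n\le N}a_n\lambda_j(n)\Big)^2=\sum_{l\le N^2}b_l\lambda_j(l),\qquad b_l=\sum_{d\ge1}\sum_{m_1m_2=l}a_{dm_1}a_{dm_2}.
$$
By the triangle inequality in $d$ and the divisor bound,
$$
\|b\|_2\ll T^\epsilon\sum_d\sum_m|a_{dm}|^2\ll T^\epsilon\|a\|_2^2.
$$
We sum \eqref{eq:holder} over $t_j\le T$ and apply Proposition \ref{prop:jutila} for each $s$. As $N^2\le T$, we find
$$
\sum_{t_j\le T}|\phi_j(z)|^4\ll1+T^{1+\epsilon}\int_{-2T}^{2T}\Big(y\sum_{n\le N}V_s(2\pi ny)^2\Big)^2ds.
$$
By Proposition \ref{prop:K} and Cauchy--Schwarz the integrand is
$$
\ll y\Big(\sum_{n\le N}\frac1n\Big)\sum_{n\le N}\frac1{1+|2\pi ny-|s||}.
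$$
The integral is therefore $\ll yN\log^2T=T\log^2T$.
\end{proof}

Propositions \ref{prop:low} and \ref{prop:high} together prove Theorem \ref{thm:1}. Combining it with Proposition \ref{prop:weil} by Cauchy--Schwarz gives the estimate behind both applications.

\begin{cor}\label{cor:weighted}
For all $z\in\BH$ and $T,N\ge1$ we have
$$
\sum_{t_j\le T}|\phi_j(z)|^2\Big|\sum_{n\le N}a_n\lambda_j(n)\Big|\ll(TN)^\epsilon\big(T^2\|a\|_2+TN^{\frac14}\|a\|_1\big).
$$
\end{cor}

We come to Theorem \ref{thm:2}. The treatment of the cusps and the amplifier are taken from \cite{Ste17}, where the amplified inequality is derived from the Bergman kernel of real weight \cite[Theorem 4]{Ste16}. What changes is the estimate for the resulting sum over matrices. Put
$$
S_k(n,z)=\frac1{\sqrt n}\sum_{\substack{\gamma\in M_2(\BZ)\\ \det\gamma=n}}\big(1+u(\gamma z,z)\big)^{-\frac k2}.
$$
This is a $\Gamma$-invariant function of $z$.

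\begin{prop}\label{prop:steiner}
Let $f$ be as in Theorem \ref{thm:2} and $\mathbf f(z)=y^{\frac k2}|f(z)|$. Let $g$ run over the three matrices $\sm1001$, $\sm0{-1/2}20$ and $\sm1021$. Then the following statements hold.
\begin{enumerate}
\item $\sup_{z\in\BH}\mathbf f(z)=\max_g\sup_{y\ge\sqrt3/8}\mathbf f(gz)$.
\item $\mathbf f(gz)\ll k^{\frac5{12}+\epsilon}$ for $y\ge k^{\frac14}$.
\item Let $L\ge3$. Put $a_1=L$. Put $a_n=1$ if $n=p^2q^2$ or $n=p^4q^4$ with primes $p,q\in[L,2L)$, not necessarily distinct. Put $a_n=0$ otherwise. Then
$$
\mathbf f(gz)^2\ll kL^{-2+\epsilon}\sum_na_nS_k(n,z).
$$
\end{enumerate}
\end{prop}

\begin{proof}
See \cite[\S3]{Ste17}. Part (2) is the conclusion of \S3.1 there, and rests on the Weyl-type bound for quadratic twists \cite{You17}. Part (3) is the amplified inequality of \S3.2 there, in which we have dropped the condition $4\mid c$ by positivity.
\end{proof}

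In \cite{Ste17} the determinants $p^4q^4$ are treated as general squares when the generic matrices are counted. We keep their sparseness by expanding $S_k$ in Maass forms.

\begin{prop}\label{prop:sparse}
Let $k\ge5$, $N\ge1$ and $z\in\CF$ with $y\le k^{\frac14}$. Then
$$
\sum_{n\le N}a_nS_k(n,z)\ll(kN)^\epsilon\Big(\|a\|_2+\big(N^{\frac14}k^{-\frac12}+N^{\frac12}k^{-1}+k^{-\frac14}\big)\|a\|_1\Big).
$$
\end{prop}

\begin{proof}
We apply Proposition \ref{prop:pretrace} with the pair \eqref{eq:pair2}. We have $h(\frac i2)=8\pi/(k-2)$, so the constant function contributes $\ll N^{\frac12+\epsilon}k^{-1}\|a\|_1$. For real $t$ and $\sigma=\frac{k-1}2\ge2$,
$$
\frac{|\Gamma(\sigma+it)|^2}{\Gamma(\sigma)^2}=\prod_{l\ge0}\Big(1+\frac{t^2}{(\sigma+l)^2}\Big)^{-1}\le\Big(1+\frac{t^2}{4\sigma^2}\Big)^{-\sigma}\le\Big(1+\frac{t^2}{8\sigma}\Big)^{-2}.
$$
Hence $h(t)\ll k^{-1}(1+t^2/k)^{-2}$. We cut the spectrum at the points $T=2^lk^{\frac12}$, $l\ge0$. By Corollary \ref{cor:weighted} the cusp forms contribute
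$$
\ll(kN)^\epsilon k^{-1}\big(k\|a\|_2+k^{\frac12}N^{\frac14}\|a\|_1\big).
$$
By Proposition \ref{prop:eis} and the bound $\eta_t(n)\ll n^\epsilon$, the Eisenstein series contribute $\ll(kN)^\epsilon k^{-1}k^{\frac34}\|a\|_1$.
\end{proof}

To prove Theorem \ref{thm:2} we may assume that $k$ is large. By Proposition \ref{prop:steiner}(1) and (2) we may also assume $\sqrt3/8\le y\le k^{\frac14}$. The point of $\CF$ that is equivalent to $z$ then has imaginary part at most $\max(y,1/y)\le k^{\frac14}$. The sequence in Proposition \ref{prop:steiner}(3) is supported on $n\le2^8L^8$ and has $\|a\|_2\ll L$ and $\|a\|_1\ll L^2$. So Proposition \ref{prop:sparse} gives
$$
\mathbf f(gz)^2\ll(kL)^\epsilon\big(kL^{-1}+k^{\frac12}L^2+L^4+k^{\frac34}\big).
$$
With $L=k^{\frac16}$ the right hand side is $\ll k^{\frac56+\epsilon}$, which proves Theorem \ref{thm:2}.

It remains to prove Theorem \ref{thm:3}. We may assume $\rho\ge n^{-\frac12}$, as the claim is trivial otherwise. Fix a smooth function $F_0\ge0$ on $\BR$ that is supported in $[-1,1]$ and has $F_0(0)>0$. Let $F(u)$ be the multiple of $F_0(u/\sinh^2\frac\rho2)$ whose Selberg transform satisfies $h(\frac i2)=1$. Then $F(u(z,w))$ vanishes when $z$ and $w$ are at distance more than $\rho$. Integration by parts gives $h(t)\ll(1+\rho|t|)^{-2}$ for real $t$. The function
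$$
\Psi(w)=\frac1{2\sqrt n\,\eta_{i/2}(n)}\sum_{\det\gamma=n}F(u(\gamma z,w))
$$
vanishes on the set in question, so that set has measure $\ll\|\Psi-\frac3\pi\|_2^2$. By Proposition \ref{prop:pretrace} and Parseval's identity,
$$
\Big\|\Psi-\frac3\pi\Big\|_2^2\le\frac1n\Big(\sum_jh(t_j)^2\lambda_j(n)^2\phi_j(z)^2+\frac1{4\pi}\int_\BR h(t)^2\eta_t(n)^2|E_t(z)|^2dt\Big).
$$
Since $\lambda_j(n)^2=\sum_{d\mid n}\lambda_j(d^2)$, Corollary \ref{cor:weighted} with $N=n^2$ shows that
$$
\sum_{t_j\le T}\lambda_j(n)^2\phi_j(z)^2\ll(Tn)^\epsilon\big(T^2+Tn^{\frac12}\big).
$$
By Proposition \ref{prop:eis} the continuous spectrum obeys the same bound for $z\in\Omega$. Cutting the spectrum at $T=2^l/\rho$, $l\ge0$, we arrive at
$$
\Big\|\Psi-\frac3\pi\Big\|_2^2\ll_\Omega n^\epsilon\big(\rho^{-2}n^{-1}+\rho^{-1}n^{-\frac12}\big)\ll\rho^{-1}n^{-\frac12+\epsilon}.
$$
This proves Theorem \ref{thm:3}.

\end{document}
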